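\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\rO}{\mathrm{O}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\fs}{\mathfrak s}
\newcommand{\brho}{\boldsymbol\rho}
\newcommand{\btau}{\boldsymbol\tau}
\newcommand{\bpi}{\boldsymbol\pi}
\newcommand{\bsig}{\boldsymbol\sigma}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Speh}{Speh}
\DeclareMathOperator{\Des}{Des}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\len}{length}

\title{Local descent and the unitary non-tempered Gan--Gross--Prasad problem for $p$-adic orthogonal groups}
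\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $W$ be a non-degenerate hyperplane in a quadratic space $V$ over a $p$-adic field. We determine the direct integral decomposition of the restriction to $\rO(W)$ of every member of every Arthur packet of $\rO(V)$. The spectrum is indexed by tempered parameters, and each fibre is a local descent of the end of a complementary series. We compute these descents in terms of Aubert duality and root numbers.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The non-tempered conjectures of Gan, Gross and Prasad \cite{GGP2} concern the smooth quotients of the restriction of a representation of Arthur type. For general linear groups the local conjecture is now a theorem. The $p$-adic case is due to Chan \cite{Chan}, and Boisseau \cite{Boi} obtained the invariant forms at all places as residues of Zeta integrals. For $p$-adic orthogonal and unitary groups, Chen, Chong and Wang \cite{CCW} have shown that relevance implies distinction in the $L$-packet contained in the Arthur packet.

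Representations of Arthur type are unitary, so one may also ask for the direct integral decomposition of their restriction. This problem is discussed in the introduction of \cite{GGP2}. As pointed out there, the results of Clozel, Venkatesh and Hendrickson \cite{Clo,Ven,Hen} describe the unipotent class attached to the spectrum, but not which representations occur. We solve the problem for $p$-adic orthogonal groups and for all members of the Arthur packet.

\subsection{The unitary branching law}

\subsubsection{Setting}

Let $F$ be a $p$-adic field, $\nu$ its absolute value and $WD_F$ its Weil--Deligne group. Let $V$ be a quadratic space over $F$ and $W\subset V$ a non-degenerate hyperplane. Put $H=\rO(W)$. The parameters of $H$ have dimension $n=2\lfloor \dim W/2\rfloor$. We say that a representation of $WD_F$ is \emph{of type $H$} if it is orthogonal when $\dim W$ is even, and symplectic when $\dim W$ is odd.

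Let $S_b$ be the $b$-dimensional irreducible representation of $\SL_2(\mathbb C)$, with $S_0=0$. For an Arthur parameter $\psi$ of $\rO(V)$ write
\[
\psi=\bigoplus_i\delta_i\boxtimes S_{b_i},\qquad \psi^-=\bigoplus_i\delta_i\boxtimes S_{b_i-1},
\]
where the $\delta_i$ are irreducible bounded representations of $WD_F$. The packet $\Pi_\psi$ consists of the irreducible representations of $\rO(V)$ whose restriction to $\SO(V)$ lies in Arthur's packet. We identify bounded representations of $WD_F$ with tempered representations of general linear groups.

Let $\Phi_d$ be the set of bounded $d$-dimensional representations of $WD_F$ of type $H$. Each of them can be written
\begin{equation}\label{eq:phi}
\phi=\delta'_1\oplus\dots\oplus\delta'_l\oplus\tau\oplus\tau^\vee,
\end{equation}
with the $\delta'_i$ irreducible, distinct and of type $H$. We call $\phi$ \emph{discrete} if $\tau=0$. Twisting the summands of $\tau$ by unitary unramified characters gives $\Phi_d$ a Lebesgue measure class $d\phi$, whose atoms are the discrete parameters.

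\subsubsection{The split case and the tempered case}

For general linear groups, the answer follows from Bernstein's theorem on the restriction to the mirabolic subgroup \cite{Ber1}. The spectrum consists of the representations with parameter $\psi^-\oplus\phi$, for all tempered $\phi$. For orthogonal groups and tempered $\psi$, the answer follows from Waldspurger's proof of the Gross--Prasad conjecture \cite{Wal} and from \cite[\S6]{SV}. It rests on the convergence of integrals of matrix coefficients, which fails in general for non-tempered $\psi$.

\subsubsection{The non-tempered case}

Let $\pi\in\Pi_\psi$ and let $\delta$ be irreducible of type $H$. M\oe glin has normalized the intertwining operator on $\delta\nu^s\rtimes\pi$ by means of $\psi$. Its image $\pi_\delta$ at $s=1/2$ is zero or an irreducible member of $\Pi_{\psi\oplus\delta\boxtimes S_2}$, which she determines explicitly \cite{Mo3,Mo4}.

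For even $m$, let $B_m$ be the Bessel module functor with values in representations of the group in the Witt tower of $H$ whose parameters have dimension $m$ (see \S\ref{ss:bessel}). For $\phi$ as in \eqref{eq:phi}, with any order on the $\delta'_i$, define the \emph{descent}
\begin{equation}\label{eq:des}
\Des(\pi,\phi)=\tau\rtimes B_{n-2\dim\tau}\big((\cdots(\pi_{\delta'_1})\cdots)_{\delta'_l}\big).
\end{equation}

\begin{theorem}\label{thm:main}
Let $\pi\in\Pi_\psi$ and $d=n-\dim\psi^-$. There is an isomorphism of unitary representations
\[
\pi|_H\simeq\int^\oplus_{\Phi_d}\Des(\pi,\phi)\,d\phi .
\]
For almost all $\phi$, the representation $\Des(\pi,\phi)$ is a sum of distinct members of $\Pi_{\psi^-\oplus\phi}$. It has at most one summand if $\dim V$ is odd, and at most two if $\dim V$ is even.
\end{theorem}

In particular the discrete spectrum of $\pi|_H$ is the sum of the $\Des(\pi,\phi)$ with $\phi$ discrete. The pairs $(\psi,\psi^-\oplus\phi)$ are relevant in the sense of \cite{GGP2}.

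\subsection{Computation of the fibres}\label{ss:explicit}

Write $\pi=Z(\zeta,\eta)$ if the Aubert dual of the irreducible representation $\pi$ has enhanced $L$-parameter $(\zeta,\eta)$. Here
\[
\zeta=\bigoplus_j\zeta_j,\qquad \zeta_j=\rho_j\nu^{x_j}S_{c_j},
\]
with $\rho_j$ an irreducible bounded representation of the Weil group $W_F$ and $x_j$ real. An index $j$ is \emph{good} if $\zeta_j$ is self-dual with the same sign as $\zeta$. The enhancement $\eta$ assigns a sign to each good index and is constant on isomorphic summands. It is taken up to multiplication by $j\mapsto(-1)^{\dim\zeta_j}$. The pair $(\zeta,\eta)$ determines $\pi$ up to twist by $\det$.

If $\rho$ is symplectic and $\rho'$ is orthogonal, put
\[
\varepsilon(\rho,\rho')=\varepsilon(\rho',\rho)=\varepsilon(\tfrac12,\rho\otimes\rho')\det\rho'(-1)^{\dim\rho/2}.
\]
Let $K=\{1\}$ if $\dim V$ is odd and $K=\{\pm1\}$ if it is even. Put $\zeta_j^-=\rho_j\nu^{x_j}S_{c_j-1}$ and $\zeta^-=\bigoplus\zeta_j^-$. For $\kappa\in K$ and good $j$, put
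\begin{equation}\label{eq:eta}
\eta_\kappa(j)=\eta(j)\,\kappa^{\dim\zeta_j}\,(-1)^{n_j-1}\prod_{\substack{i\text{ good}\\ c_i\not\equiv c_j\ (2)}}\varepsilon(\rho_i,\rho_j),
\end{equation}
where $n_j$ is the number of good $i$ with $\rho_i\simeq\rho_j$.

We use the following convention throughout. The representation attached to a parameter and a system of signs is zero unless the signs agree on isomorphic summands, equal $1$ on zero summands, and define a representation of the group under consideration.

\begin{theorem}\label{thm:top}
Let $\pi=Z(\zeta,\eta)$ be an irreducible representation of a group in the Witt tower of $\rO(V)$.
\begin{enumerate}
\item We have $B_m(\pi)=0$ for $m<\dim\zeta^-$. If $m=\dim\zeta^-$ is even, then
\[
B_m(\pi)\simeq\bigoplus_{\kappa\in K}Z(\zeta^-,\eta_\kappa).
\]
\item If $\pi\in\Pi_\psi$, then $\dim\zeta^-\geq\dim\psi^-$. For $m=\dim\psi^-$, the module $B_m(\pi)$ is a sum of distinct members of $\Pi_{\psi^-}$.
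\end{enumerate}
\end{theorem}

The Bessel module in \eqref{eq:des} is of the kind considered in (2), so it is computed by (1). The ambiguity by $\det$ disappears on restriction to $\SO(W)$.

\subsection{Remarks on Theorems \ref{thm:main} and \ref{thm:top}}

\subsubsection{What is used}

We use the endoscopic classification through the properties listed in \S\ref{ss:temp} and \S\ref{ss:arthur}. For quasi-split groups these come from the work of Arthur, M\oe glin and Xu, and our results inherit any hypothesis that remains in \cite{Art,AGIKMS}. For the other pure inner forms the literature is less complete. There we take the same properties as given, as is done in \cite{GGP2,CCW}. The proofs only involve the Witt towers of $V$ and $W$.

\subsubsection{Scope}

For split odd orthogonal groups, the Aubert duals needed to apply Theorem \ref{thm:top} are computed by the algorithms of \cite{AM,Ato2}. We determine the class of the spectral measure but not its density. We do not treat Archimedean fields, or complementary series that are not of Arthur type.

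\subsection{About the proofs}

The restriction of $\delta\rtimes\pi$ to the subgroup of corank one is a Bessel induction of $\pi$, and it has essentially the same spectrum as $\pi|_H$. Along the complementary series $\delta\nu^s\rtimes\pi$, the spectral measure gets multiplied by a function
\[
\sigma\longmapsto c(s)\,\gamma(s+\tfrac12,\delta\times\sigma).
\]
At $s=1/2$, only the $\sigma$ for which the $\gamma$-factor has an extra pole survive. These are the $\sigma$ whose parameter $\phi$ contains $\delta$. Thus passing from $\pi$ to $\pi_\delta$ isolates part of the spectrum and lowers $d$. The same limit with $\delta\times\delta^\vee$ gives the continuous spectrum. When $d=0$, the Bessel module has finite length and the problem is algebraic.

The descent construction is due to Ginzburg, Rallis and Soudry \cite{GRS}, and its twisted form to Jiang and Zhang \cite{JZ1,JZ2}. Limits in which poles of $\gamma$-factors concentrate a spectral measure were used in a different setting by Beuzart-Plessis \cite{BP}. The deduction of Theorem \ref{thm:top}(1) from the anti-tempered case follows Zelevinsky's computation of highest derivatives \cite{Zel}.

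\subsection{A simple example}

Let $\psi=\rho\boxtimes S_b$, with $\rho$ an irreducible representation of $W_F$. Then $\pi=Z(\rho S_b,\eta)$ for a sign $\eta$. Let $\phi=\rho_1\oplus\dots\oplus\rho_l\in\Phi_d$ be discrete, where the $\rho_i$ are representations of $W_F$ different from $\rho$. The representation to which the Bessel functor is applied in \eqref{eq:des} is
\[
Z\big(\rho S_b\oplus\rho_1S_2\oplus\dots\oplus\rho_lS_2,\ (\eta,1,\dots,1)\big).
\]
Its descent consists of representations $Z(\rho S_{b-1}\oplus\phi,\eta')$. If $b$ is even, then $\eta'=(\eta,1,\dots,1)$. If $b$ is odd, then
\[
\eta'=\Big(\eta\prod_i\varepsilon(\rho,\rho_i),\ \varepsilon(\rho,\rho_1),\dots,\varepsilon(\rho,\rho_l)\Big).
\]
For $b=1$ the first sign has to be $1$, and we recover the tempered Gross--Prasad rule. For odd $b\geq3$ the root number is no longer an obstruction. It selects a member of the packet.

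\subsection{Organization of the paper}

Section \ref{s:prel} collects the results that we quote and defines the spectral measures. Theorem \ref{thm:top} is proved in \S\ref{s:top}. In \S\ref{s:fe} we prove the functional equation of Bessel functionals. We apply it to complementary series in \S\ref{s:comp}, and we prove Theorem \ref{thm:main} in \S\ref{s:proof}.

\section{Preliminaries}\label{s:prel}

\subsection{Notation}

For even $m$ and $n$, let $V_m$ and $W_n$ be the spaces in the Witt towers of $V$ and $W$ whose parameters have dimension $m$ and $n$. From now on $n$ is variable. The letters $\pi$ and $\sigma$ denote representations of some $\rO(V_m)$ and $\rO(W_n)$ respectively. Irreducible representations of these groups are self-dual.

Parabolic subgroups are stabilizers of isotropic flags, so the split group $\rO(2)$ has no supercuspidal representation. Let $r_k$ be the normalized Jacquet functor for the Levi subgroup with one factor $\GL_k$. Let $\Jac_{\rho\nu^x}\pi$ be the sum of the $\pi'$ over the constituents $\rho\nu^x\otimes\pi'$ of $r_{\dim\rho}\pi$. For Aubert duality on full orthogonal groups see \cite{Jan}. It exchanges $\Jac_{\rho\nu^x}$ and $\Jac_{\rho^\vee\nu^{-x}}$. Aubert duals of tempered representations are called \emph{anti-tempered}.

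We write $\lambda(\cdot)$ for the infinitesimal character of a parameter or of a representation. It is the semisimple representation of $W_F$ obtained by replacing each $S_a$ by $\nu^{(a-1)/2}\oplus\dots\oplus\nu^{(1-a)/2}$. A tempered parameter is determined by its infinitesimal character.

Let $q$ be the cardinality of the residue field. Let $x$ be a self-dual virtual representation of $W_F$, and let $m(\cdot,x)$ denote multiplicities in $x$. By multiplicativity, the order of the pole of $\gamma(\cdot,\rho S_a\otimes x)$ at $z$ is
\begin{equation}\label{eq:order}
m(\rho\nu^{z-(a+1)/2},x)-m(\rho\nu^{z+(a-1)/2},x).
\end{equation}
Suppose also that $x\simeq\bar x$, as is the case for the infinitesimal character of a unitary representation. Then $m(\rho\nu^y,x)=m(\rho\nu^{-y},x)$ for real $y$. For $\delta=\rho S_a$, the order of the pole at $z=1$ is
\[
m_\delta(x):=m(\rho\nu^{(a-1)/2},x)-m(\rho\nu^{(a+1)/2},x).
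\]
We call $x$ \emph{half-integral} if only exponents $y\in\frac12\mathbb Z$ occur. In that case
\begin{equation}\label{eq:sum}
x=\sum_\delta m_\delta(x)\lambda(\delta).
\end{equation}

\subsection{Bessel modules}\label{ss:bessel}

The smaller of $V_m$ and $W_n$ embeds in the larger with split complement of odd dimension. This defines a unipotent subgroup $\cN$ of the larger group and a character $\xi$ of $\cN$ \cite[\S12]{GGP1}. For a smooth representation $\pi$ of $\rO(V_m)$ put
\[
B_n(\pi)=\pi_{\cN,\xi}\quad\text{if }W_n\subset V_m,\qquad
B_n(\pi)=\text{c-ind}_{\cN\rO(V_m)}^{\rO(W_n)}(\xi\otimes\pi)\quad\text{if }V_m\subset W_n.
\]
Put $B_n=0$ if $W_n$ does not exist. These functors are exact. For irreducible $\pi$ and $\sigma$ we have $\dim\Hom(B_n(\pi),\sigma)\leq1$ \cite{AGRS,GGP1}. Let $o(\pi)$ be the least $n$ with $B_n(\pi)\neq0$.

Let $\tau^{(j)}$ be the Bernstein--Zelevinsky derivatives of a smooth representation $\tau$ of $\GL_k$, and put $\Wh(\tau)=\tau^{(k)}$. Let $\Gamma_k$ be the compactly induced Gelfand--Graev representation of $\GL_k$.

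\begin{lem}\label{lem:mackey}
The following filtrations exist and are functorial. The same holds with the two towers exchanged.
\begin{enumerate}
\item $B_n(\tau\rtimes\pi)$ has graded pieces $\nu^{1/2}\tau^{(j)}\rtimes B_{n-2(k-j)}(\pi)$ for $0\leq j\leq k$. The piece $\Wh(\tau)\otimes B_n(\pi)$ is a submodule.
\item $r_kB_n(\pi)$ has graded pieces parabolically induced from $\nu^{1/2}B_{n-2k}(r_i\pi)\otimes\Gamma_{k-i}$ for $0\leq i\leq k$.
\end{enumerate}
\end{lem}

\begin{proof}
When $W_n$ is the smaller space, (1) is the orbit computation of \cite[\S1.4]{MW} in corank one and of \cite[Theorem 5.1]{GRS} in general. When it is the larger space, one applies the corank one case to $\rho\times\tau\rtimes\pi$ for an auxiliary supercuspidal $\rho$, as in \cite[Theorem 15.1]{GGP1}. Statement (2) is adjoint to (1) for the other tower. It is obtained by taking the regular representation of the Levi subgroup as inducing datum.
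\end{proof}

\begin{cor}\label{cor:top}
Let $\pi$ have finite length and let $n\leq o(\pi)$.
\begin{enumerate}
\item Put $\pi'=\Speh(\delta,b)\nu^x\rtimes\pi$ and $n'=n+2(b-1)\dim\delta$. Then $o(\pi')\geq n'$ and
\[
B_{n'}(\pi')=\Speh(\delta,b-1)\nu^x\rtimes B_n(\pi).
\]
\item We have $o(\Jac_{\rho\nu^x}\pi)\geq n-2\dim\rho$ and, up to semisimplification,
\[
\Jac_{\rho\nu^{x+1/2}}B_n(\pi)=B_{n-2\dim\rho}(\Jac_{\rho\nu^x}\pi).
\]
\end{enumerate}
\end{cor}

\begin{proof}
The highest derivative of $\Speh(\delta,b)$ is $\Speh(\delta,b-1)\nu^{-1/2}$, which gives (1). The piece $i=k$ of Lemma \ref{lem:mackey}(2) shows that $o(r_k\pi)\geq n-2k$ for all $k$. The pieces with $i<k$ therefore vanish.
\end{proof}

\subsection{Tempered representations and standard modules}\label{ss:temp}

Write $\pi(\zeta,\eta)$ for the tempered representation with enhanced parameter $(\zeta,\eta)$. In (T1)--(T3) all indices are good. For a set $S$ of indices with $c_j\geq2$, let $\zeta_S$ be obtained by replacing $c_j$ by $c_j-2$ for $j\in S$.

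\begin{itemize}
\item[(T1)] \cite{Xu1,Ato1}. Let $x>0$. Then $\Jac_{\rho\nu^x}\pi(\zeta,\eta)=0$ unless $\rho S_{2x+1}\subset\zeta$. If $\zeta_j=\rho S_{2x+1}$ has multiplicity one, this module is $\pi(\zeta_{\{j\}},\eta)$. If $\zeta$ is discrete, it vanishes for $x\leq0$.

\item[(T2)] \cite{Mo5,Xu1}. Let $\pi$ be supercuspidal and $\rho$ self-dual. The summands of the parameter of $\pi$ that involve $\rho$ form a chain $\rho S_{2\alpha-1},\rho S_{2\alpha-3},\dots$ with alternating signs, $\rho S_0$ having sign $1$. Here $\alpha\geq0$ is the reducibility point of $\rho\nu^s\rtimes\pi$. It is an integer if $\rho$ has the sign of the parameter, and lies in $\frac12+\mathbb Z$ otherwise. If $\alpha>0$, the square-integrable subrepresentation at $s=\alpha$ is obtained by replacing $S_{2\alpha-1}$ by $S_{2\alpha+1}$.

\item[(T3)] \cite{Wal,AG,Che}. For summands of opposite signs put
\begin{equation}\label{eq:pairing}
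\langle\rho S_c,\rho'S_{c'}\rangle=
\begin{cases}
\varepsilon(\rho,\rho')&\text{if $c$ and $c'$ are odd},\\
(-1)^{\min(c,c')}&\text{if }\rho\simeq\rho',\\
1&\text{otherwise},
\end{cases}
\end{equation}
and extend bimultiplicatively. Let $\pi=\pi(\zeta,\eta)$ and $\sigma=\pi(\zeta',\eta')$. Let $\bar m(\pi,\sigma)$ be the sum of $\dim\Hom(B_n(\pi),\sigma')$ over the set $\sigma'\in\{\sigma,\sigma\otimes\det\}$. It is zero unless $\eta'$ is equivalent to $i\mapsto\langle\zeta'_i,\zeta\rangle$. In that case it is the number of $\kappa\in K$ such that
\[
\eta(j)\kappa^{\dim\zeta_j}=\langle\zeta_j,\zeta'\rangle\quad\text{for all }j.
\]
Moreover $\Ext^i(B_n(\pi),\sigma)=0$ for $i>0$.

\item[(T4)] \cite{Sol}. The parameter of a constituent of a standard module with parameter $\zeta$ is at least $\zeta$ in the closure order. We only use that the number $k(\zeta)=\sum_j\dim\rho_j=\dim\zeta-\dim\zeta^-$ does not increase.
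\end{itemize}

Statement (T3) is the Gross--Prasad recipe, with the root numbers of $\rho\otimes\rho'\otimes S_c\otimes S_{c'}$ written out. The usual sign differs from \eqref{eq:pairing} by $\det\rho(-1)^{\lfloor c/2\rfloor\dim(\rho'S_{c'})}$, where $\rho S_c$ is the symplectic summand. This does not change the classes of the two characters.

\subsection{Arthur packets}\label{ss:arthur}

\begin{itemize}
\item[(A1)] \cite{Art,Mo1,Xu2}. The members of $\Pi_\psi$ are unitary with infinitesimal character $\lambda(\psi)$. Aubert duality exchanges the two $\SL_2$ in $\psi$. Suppose that $\delta\boxtimes S_b$ is not self-dual with the sign of $\psi$. Then $\Speh(\delta,b)\rtimes\pi$ is irreducible for $\pi\in\Pi_\psi$, and these representations form the packet of $\psi\oplus(\delta\oplus\delta^\vee)\boxtimes S_b$. A parameter without such summands is \emph{of good parity}.

\item[(A2)] \cite{Mo2,Xu2}. Let $\psi=\bigoplus\rho_iS_{a_i}\boxtimes S_{b_i}$ be of good parity, with the $b_i$ large and far apart compared with the $a_i$. The members of $\Pi_\psi$ are the following $Z(\zeta,\eta)$. For each summand $\rho S_a\boxtimes S_b$ choose $0\leq l\leq a/2$. Its contribution to $\zeta$ is
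\[
\rho\,(S_b\otimes S_{a-2l})\ \oplus\bigoplus_{0\leq j<l}\big(\rho\nu^{(a-1)/2-j}\oplus\rho\nu^{j-(a-1)/2}\big)S_b,
\]
and $\eta$ alternates along the constituents of $S_b\otimes S_{a-2l}$.

\item[(A3)] \cite{Art}, \cite[Appendix C]{Xu1}. Add up the members of $\Pi_\psi$ that have a given character of the component group. These sums span the same space as the endoscopic transfers of the stable characters attached to the decompositions $\psi=\psi_1\oplus\psi_2$. The stable characters are determined by twisted transfer to products of Speh representations. Both transfers commute with Jacquet functors.

\item[(A4)] \cite{Mo3,Mo4}. Let $R=\mathrm{Sym}^2$ if $\dim V$ is odd and $R=\wedge^2$ if it is even. For tempered $\tau$ and $\pi\in\Pi_\psi$, let $M(s):\tau\nu^s\rtimes\pi\to\tau^\vee\nu^{-s}\rtimes\pi$ be the standard operator, and put
\[
N(s)=\frac{L(1+s,\tau\times\psi)L(1+2s,R\tau)}{L(s,\tau\times\psi)L(2s,R\tau)}M(s).
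\]
If $\tau=\delta$ is square-integrable, $N(s)$ is holomorphic for $\Re s\geq0$. If moreover $\delta$ is of type $H$, the image $\pi_\delta$ of $N(1/2)$ is zero or an irreducible member of $\Pi_{\psi\oplus\delta\boxtimes S_2}$.
\end{itemize}

We include in $N(s)$ the usual $\varepsilon$-factors, which are monomials in $q^{-s}$. The operators then satisfy the usual product and adjunction formulas and are unitary for $\Re s=0$.

\subsection{Spectral measures}\label{ss:measure}

We need a spectral measure for $B_n(\pi)$ in every corank. Fix $n$ and a Bernstein component $\fs$ of $\rO(W_n)$. Choose a unitary supercuspidal representation $\varrho$ of $\GL_r$ with no self-dual unramified twist. We take $r$ large compared with $n$ and with the ranks of the groups on which $\pi$ will be considered.

Put $n^+=n+2r$ and $H^+=\rO(W_{n^+})$. Parabolic induction is an equivalence from $[\varrho]\times\fs$ to a Bernstein component $\fs^+$ of $H^+$. Its inverse is the $[\varrho]$-part of the Jacquet module. The equivalence matches invariant Hermitian forms and preserves positivity. So the unitary dual of $\fs^+$ consists of the $\varrho\nu^{iy}\rtimes\sigma$ with $y$ real and $\sigma$ unitary.

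For unitary $\pi$, let $\cH(\pi)$ be the $\fs^+$-part of the $L^2$-completion of $B_{n^+}(\pi)$. By Lemma \ref{lem:mackey}(2), the module $B_{n^+}(\pi)_{\fs^+}$ corresponds to
\[
Y=(\Gamma_r)_{[\varrho]}\otimes B_n(\pi)_\fs ,
\]
which thereby acquires a positive definite invariant form. Let $\mu_\pi$ be the spectral measure class of $\rO(W_n)$ on the completion of $Y$. It is the image of the spectral measure class of $\cH(\pi)$ under $\varrho\nu^{iy}\rtimes\sigma\mapsto\sigma$.

\begin{lem}\label{lem:measure}
Let $\pi$ be irreducible and unitary.
\begin{enumerate}
\item If $B_n(\pi)$ has finite length, it is semisimple and multiplicity free. In that case $\mu_\pi$ is the class of the counting measure on its constituents in $\fs$.
\item If $W_n$ is a hyperplane in the space of $\pi$, then $\mu_\pi$ is the spectral measure class of the $\fs$-part of $\pi|_{\rO(W_n)}$.
\end{enumerate}
\end{lem}

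\begin{proof}
Statement (1) follows from the positivity of the form on $Y$ and from multiplicity one.

For (2), let $P=LU\subset H^+$ have Levi factor $\GL_r\times\rO(W_n)$. Let $U_1\subset U_2\subset\cdots$ be compact open subgroups exhausting $U$. For a vector $f$ in a smooth unitary representation of $H^+$, consider
\[
Q(f)=\lim_{i\to\infty}\int_{U_i}\langle uf,f\rangle\,du .
\]
Its existence and its value depend only on the image of $f$ in the Jacquet module. Apply this first to the representation induced from $Y$ along the opposite parabolic subgroup, with $f$ supported in the big cell. We find that $Q$ is a positive multiple of the form on $Y$.

On the other hand, $P$ has an open orbit on $\cN\rO(V_m)\backslash H^+$. Its stabilizer is the product of $\rO(W_n)$ and a maximal unipotent subgroup of $\GL_r$, on which $\xi$ is generic. The functions in $B_{n^+}(\pi)$ supported on this orbit form the space $C_c^\infty(U)\otimes\Gamma_r\otimes\pi$, and they give the piece $i=0$ of Lemma \ref{lem:mackey}(2). On them, $Q(f)$ is the square of the $L^2$-norm of the image of $f$ in $\Gamma_r\otimes\pi$. Hence the completion of $Y$ is a multiple of the $\fs$-part of $\pi|_{\rO(W_n)}$.
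\end{proof}

\section{The first Bessel module}\label{s:top}

\subsection{An Euler--Poincar\'e formula}

Let $\pi$ have finite length and let $\sigma$ be irreducible and tempered. Let $e(\pi,\sigma)$ be the sum over the set $\sigma'\in\{\sigma,\sigma\otimes\det\}$ of
\[
\sum_i(-1)^i\dim\Ext^i(B_n(\pi),\sigma').
\]
The dimensions are finite (see \cite{Che}).

\begin{lem}\label{lem:EP}
If $\zeta$ is discrete, then
\[
e(Z(\zeta,\eta),\sigma)=\pm\sum_{S\subset\{j\,:\,c_j\geq2\}}(-1)^{|S|}\,\bar m(\pi(\zeta_S,\eta),\sigma).
\]
\end{lem}

\begin{proof}
The Euler--Poincar\'e pairing vanishes on a group with non-compact centre. By Lemma \ref{lem:mackey}(1) and second adjointness we get $e(\tau\rtimes\pi',\sigma)=\dim\Wh(\tau)\,e(\pi',\sigma)$.

By definition, $\pm Z(\zeta,\eta)$ is the sum of the $(-1)^{l(\tau)}\hat\tau\rtimes\pi'$ over the constituents $\tau\otimes\pi'$ of all the $r_k\pi(\zeta,\eta)$. Here $l(\tau)$ is the size of the cuspidal support of $\tau$, and $\hat\tau$ is its Aubert dual.

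Order this support by fixing an order on the $\rho$, and then by weakly increasing exponents. The representation $\hat\tau$ is generic if and only if the Jacquet module of $\tau$ contains the ordered support. By (T1), the ordered supports that occur for $\pi(\zeta,\eta)$ are the $(\rho_j\nu^{(c_j-1)/2})_{j\in S}$. They have no repetition, and the corresponding $\pi'$ add up to $\pi(\zeta_S,\eta)$. We conclude by the vanishing statement in (T3).
\end{proof}

\subsection{Anti-tempered representations}

\begin{prop}\label{prop:anti}
Theorem \ref{thm:top}(1) holds if $\zeta$ is tempered.
\end{prop}

\begin{proof}
We use the following consequence of \eqref{eq:pairing}:
\begin{equation}\label{eq:flip}
\text{lowering $c_j$ by $2$ changes $\langle\zeta_j,\delta'\rangle$ if and only if $\delta'\simeq\zeta_j^-$.}
\end{equation}

\emph{Step 1.} We show that $o(\pi)\geq\dim\zeta^-$, and that in case of equality $B_{o(\pi)}(\pi)$ has finite length with constituents of the form $Z(\zeta^-,\cdot)$. We use induction on $\dim\zeta$.

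If $\zeta$ is not discrete, then $\pi$ is a constituent of $\Speh(\rho,c)\rtimes\pi'$ with $\pi'$ anti-tempered, and Corollary \ref{cor:top}(1) applies. So let $\zeta$ be discrete. Put $n=o(\pi)$ and let $\sigma$ be an irreducible subquotient of $B_n(\pi)$.

Suppose that $\sigma$ is supercuspidal, with parameter $\zeta'$. Then $e(\pi,\sigma)>0$. If some non-zero $\zeta_j^-$ were missing from $\zeta'$, the terms $S$ and $S\sqcup\{j\}$ in Lemma \ref{lem:EP} would cancel by \eqref{eq:flip}. Hence $\zeta'\supset\zeta^-$, which is what we need.

Otherwise let $\rho\nu^y\otimes\sigma'$ be any constituent of a Jacquet module of $\sigma$. By Corollary \ref{cor:top}(2) and (T1), there is $j$ with $c_j\geq2$ such that $\rho\nu^y=\rho_j\nu^{1-c_j/2}$ and $\sigma'$ occurs in $B_{n-2\dim\rho}(Z(\zeta_{\{j\}},\eta))$. The dimension of $(\zeta_{\{j\}})^-$ is $\dim\zeta^--2\dim\rho$ if $c_j\geq3$, and $\dim\zeta^--\dim\rho$ if $c_j=2$. By induction $n\geq\dim\zeta^-$.

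Equality forces $c_j\geq3$, so that $y<0$, and it forces $\sigma'$ to be anti-tempered with parameter $(\zeta_{\{j\}})^-$. By Casselman's criterion the Aubert dual of $\sigma$ is then tempered. Its infinitesimal character is $\lambda(\zeta^-)$, so its parameter is $\zeta^-$. The length of $B_n(\pi)$ is finite because this holds for its supercuspidal part and for its Jacquet modules.

\emph{Step 2.} Let $\zeta$ be discrete and $n=\dim\zeta^-$. Discrete series are orthonormal for the Euler--Poincar\'e pairing \cite{Mey}. Up to sign, they agree with their Aubert duals modulo induced representations. So the multiplicity of $Z(\zeta^-,\eta')$ in $B_n(\pi)$ is $|e(\pi,\pi(\zeta^-,\eta'))|$.

By (T3) and \eqref{eq:flip}, a pair $(S,\kappa)$ contributes to Lemma \ref{lem:EP} exactly when
\[
\eta(j)\kappa^{\dim\zeta_j}=(-1)^{[j\in S]}\langle\zeta_j,\zeta^-\rangle\ \text{ for all $j$},
\qquad \eta'\sim\big(j\mapsto(-1)^{[j\in S]}\langle\zeta^-_j,\zeta\rangle\big).
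\]
For each $\kappa$ the first condition determines $S$. The second then says that $\eta'$ is equivalent to
\begin{equation}\label{eq:eta2}
j\longmapsto\eta(j)\kappa^{\dim\zeta_j}\langle\zeta_j,\zeta^-\rangle\langle\zeta_j^-,\zeta\rangle .
\end{equation}
The set $S$ is allowed if and only if \eqref{eq:eta2} equals $1$ whenever $c_j=1$. Two values of $\kappa$ that give the same $\eta'$ give the same $S$, so there is no cancellation.

Now compute $\langle\zeta_j,\zeta_i^-\rangle\langle\zeta_j^-,\zeta_i\rangle$ from \eqref{eq:pairing}. It is $-1$ if $i\neq j$ and $\rho_i\simeq\rho_j$. It is $\varepsilon(\rho_i,\rho_j)$ if $c_i\not\equiv c_j\pmod 2$, and $1$ in the remaining cases. Thus \eqref{eq:eta2} is $\eta_\kappa$.

\emph{Step 3.} For general tempered $\zeta$, Corollary \ref{cor:top}(1) reduces us to the case where all indices are good. Increase the $c_j$ by even integers, keeping their order, until they are far apart. Then $\pi$ is recovered from the resulting representation by (T1), lowering the smallest summand first. Apply Corollary \ref{cor:top}(2) at each step, and (T1) in the tower of $W$. The signs \eqref{eq:eta} do not change along the way, so we obtain the formula up to semisimplification. Finally $\pi$ is unitary by (A1), so $B_n(\pi)$ is semisimple by Lemma \ref{lem:measure}(1).
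\end{proof}

\subsection{Proof of Theorem \ref{thm:top}(1)}

Put $n=\dim\zeta^-$. By the Aubert dual of the Langlands classification, $\pi$ is the image of a map $I\to I'$. Here $I$ and $I'$ are induced from the $\Speh(\rho_j,c_j)\nu^{x_j}$ with $x_j$ of one sign, suitably ordered, and from an anti-tempered representation. The representation $\pi$ is the unique irreducible quotient of $I$ and the unique irreducible submodule of $I'$. It is also their only constituent with parameter $\zeta$, and it has multiplicity one.

By Corollary \ref{cor:top}(1) and Proposition \ref{prop:anti} we have $o(I)\geq n$, hence $o(\pi)\geq n$. Moreover $B_n(I)$ and $B_n(I')$ are the sums of the analogous modules for the $Z(\zeta^-,\eta_\kappa)$. Since $B_n(\pi)$ is the image of a map between them, it is a submodule of $\bigoplus_\kappa Z(\zeta^-,\eta_\kappa)$. This holds for every irreducible $\pi$.

Let $\pi'=Z(\zeta',\eta')$ be another constituent of $I$. By (T4) we have $\dim\zeta'^-\geq n$. By what we have just shown, $B_n(\pi')$ can contain a representation with parameter $\zeta^-$ only if $\zeta'^-=\zeta^-$. As $\lambda(\zeta')=\lambda(\zeta)$, this would give $\zeta'=\zeta$, which is excluded. So all the constituents $Z(\zeta^-,\eta_\kappa)$ of $B_n(I)$ come from $\pi$. \qed

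\subsection{Proof of Theorem \ref{thm:top}(2)}

By (A1) and Corollary \ref{cor:top}(1), the statement about $B_m(\pi)$ reduces to parameters of good parity. The next lemma is the Aubert dual of a standard step in the construction of packets (compare \cite{Xu2,Ato2}).

\begin{lem}\label{lem:lower}
Let $\rho S_a\boxtimes S_b$, with $b\geq2$, be a summand of a parameter $\psi$ of good parity. Suppose that every other summand $\rho S_{a'}\boxtimes S_{b'}$ has $b'<b$ or $b'>a+a'+b$. Apply to $\Pi_\psi$ the functors $\Jac_{\rho\nu^x}$ for
\[
x=\tfrac{a-b}2,\ \tfrac{a-b}2-1,\ \dots,\ 1-\tfrac{a+b}2,
\]
in this order. The constituents obtained are exactly the members of the packet in which $b$ is replaced by $b-2$.
\end{lem}

\begin{proof}
By (A3) it suffices to show that these functors, applied on the left and dually on the right, take the product of Speh representations attached to $\psi$ to the one attached to the new parameter. Signs in the character identities do not matter, because the sums in (A3) are effective.

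A factor $\Speh(\rho S_{a'},b')$ can only supply an initial part of the sequence $\frac{a'-b'}2,\dots,1-\frac{a'+b'}2$. If it supplies the last exponent, then
\[
1-\tfrac{a+b}2\leq\tfrac{a'-b'}2\leq\tfrac{a-b}2\qquad\text{and}\qquad a'+b'\geq a+b.
\]
This gives $b\leq b'<a+a'+b$. So it is the factor $\Speh(\rho S_a,b)$, which then supplies the whole sequence. The argument on the right is the same.
\end{proof}

Let $\psi$ be of good parity. Increase the $b_i$ by even integers, keeping their order, to obtain a parameter $\psi_\gg$ as in (A2). Lower the summands again, starting with the smallest. By Lemma \ref{lem:lower}, $\pi$ is a constituent of an iterated Jacquet module of some $\pi_\gg=Z(\zeta_\gg,\eta_\gg)\in\Pi_{\psi_\gg}$.

By (A2) we have $k(\zeta_\gg)=\dim\psi-\dim\psi^-$. The ratio $\eta_\kappa(j)/\eta(j)$ in \eqref{eq:eta} depends only on $\rho_j$, so it preserves the alternation in (A2). Hence, by part (1), the Bessel module of $\pi_\gg$ of size $\dim\psi_\gg^-$ is a sum of members of $\Pi_{\psi_\gg^-}$.

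Shifting the exponents in Lemma \ref{lem:lower} by $1/2$ replaces $b$ by $b-1$. Corollary \ref{cor:top}(2) and the lemma now show that $B_{\dim\psi^-}(\pi)$ has finite length with constituents in $\Pi_{\psi^-}$. It is semisimple and multiplicity free by Lemma \ref{lem:measure}(1).

It remains to see that $k(\zeta)\leq\dim\psi-\dim\psi^-$. Consider a representation induced from essentially square-integrable data, with total parameter $\zeta'$. By (T4), its constituents have $k\leq k(\zeta')$. By the geometric lemma and (T1), each $\Jac_{\rho\nu^x}$ takes it to a sum of such induced representations, without increasing $k$. Applying this to the Aubert dual of $\pi_\gg$ gives the bound in good parity. In general, the Aubert dual of $\Speh(\rho S_a,b)$ is a quotient of a product of $a$ twists of $\rho S_b$, so the same argument applies. \qed

\section{The functional equation of Bessel functionals}\label{s:fe}

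Let $\tau$ be an irreducible generic representation of $\GL_k$ and $\pi$ an irreducible representation of $\rO(V_m)$. Suppose that $W_n$ is a hyperplane in $V_{m+2k}$. Lemma \ref{lem:mackey}(1) gives an embedding
\[
j_s:B_n(\pi)\longrightarrow\tau\nu^s\rtimes\pi,
\]
polynomial in $q^{\pm s}$. Its cokernel is killed by a power of the element
\[
P_s(\sigma)=L\big(s+\tfrac12,\lambda(\tau)\otimes\lambda(\sigma)\big)^{-1}
\]
of the Bernstein centre. So if $\sigma$ is irreducible, a non-zero map $\ell:B_n(\pi)\to\sigma$ extends uniquely to a rational family $\ell_s$ on $\tau\nu^s\rtimes\pi$. We also write $\ell_{-s}$ for its extension to $\tau^\vee\nu^{-s}\rtimes\pi$.

These are the local integrals of \cite{GPSR}. The following formula is the one predicted by their unramified computation. We include a proof because we need it for arbitrary $\pi$ and $\sigma$.

\begin{prop}\label{prop:fe}
We have
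\[
\ell_{-s}\circ M(s)=u\,\frac{\gamma(s+\frac12,\tau\times\sigma)}{\gamma(s,\tau\times\pi)\,\gamma(2s,R\tau)}\;\ell_s ,
\]
where $u$ is a non-zero monomial in $q^{-s}$ and in the unramified parameters of the three cuspidal supports.
\end{prop}

\begin{proof}
Write $\tau,\pi,\sigma$ as quotients of fibres of the families
\[
\btau=\textstyle\prod_i\brho_i,\qquad \bpi=\prod_i\brho'_i\rtimes\pi_c,\qquad \bsig=\prod_j\brho''_j\rtimes\sigma_c .
\]
Here $\pi_c$ and $\sigma_c$ are supercuspidal, and $\brho_i,\brho_i',\brho_j''$ are universal unramified twists of supercuspidal representations. The families are defined over Laurent polynomial rings $A,A',A''$, and we extend scalars to their tensor product. The variable $s$ is absorbed in $A$. We write $\brho^\pm$ for either $\brho$ or $\brho^\vee$.

Let $E(X,Y)$ be the module of coinvariants of $X\otimes Y$ under the Bessel subgroup. The functor $E(\cdot,\sigma_c)$ is exact, and Lemma \ref{lem:mackey}(1) gives
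\begin{equation}\label{eq:hered}
E(\tau'\rtimes X,\sigma_c)=\Wh(\tau')\otimes E(X,\sigma_c).
\end{equation}
Thus $E(\bpi,\sigma_c)$ is free of rank at most one. Applied to $\bsig$, the same lemma shows that $E_1=E(\bpi,\bsig)$ is finitely generated. Comparing cuspidal supports, it also shows that $E_1\simeq E(\bpi,\sigma_c)$ away from the divisors
\begin{equation}\label{eq:div}
\brho''_j\nu^{1/2}\simeq(\brho'_i)^\pm .
\end{equation}

\emph{Step 1: $E_1$ is torsion free.} We work over $A'\otimes A''$. We have $E_1=(\bsig_{\cN,\xi}\otimes\bpi)_{\rO(V_m)}$. Both factors are projective over $\rO(V_m)$, since $\bpi$ and $\bsig$ are projective and both restriction and coinvariants preserve projectivity. Hence non-zero elements of $A'$ or of $A''$ act injectively on $E_1$. An associated prime $\mathfrak p$ of $E_1$ therefore meets $A'$ and $A''$ trivially.

After localizing at $\mathfrak p$, we may replace any $\brho''_j$ by its dual without changing $\bsig$. A relation \eqref{eq:div} cannot hold at $\mathfrak p$ for both $\brho''_j$ and its dual, since this would give a non-zero element of $\mathfrak p\cap A'$. So we may assume that $\mathfrak p$ lies on none of the divisors \eqref{eq:div}. Then $E_1$ is free at $\mathfrak p$, and $\mathfrak p=0$. Since $\ell\neq0$, the module $E_1$ is non-zero. It is therefore torsion free of rank one, and $E(\pi_c,\sigma_c)\neq0$.

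\emph{Step 2: reduction to $\sigma_c$.} Put $E^+=E(\btau\rtimes\bpi,\bsig)$ and $E^-=E(\btau^\vee\rtimes\bpi,\bsig)$. The maps $E_1\to E^\pm$ are generically isomorphisms, so $M$ acts on $E_1$ by a rational function $C$. By Step 1, this identity can be specialized at any $(\tau,\pi,\sigma)$ for generic $s$. It suffices to find the divisor of $C$.

Along a prime divisor that is invariant under translation in $s$, the operator $M$ and the maps $E_1\to E^\pm$ are isomorphisms. So $C$ is a unit there.

Localize at any other prime divisor. Let $E_2^\pm$ be defined like $E^\pm$, with $\sigma_c$ in place of $\bsig$. These modules are free of rank one, and Lemma \ref{lem:mackey}(1) embeds them in $E^\pm$. If $M:E_2^+\to E_2^-$ is given by $C_0$, then
\[
\ord C=\ord C_0+e^+-e^-,\qquad e^\pm=\len(E^\pm/E_1)-\len(E^\pm/E_2^\pm).
\]
By Lemma \ref{lem:mackey}(1) and Frobenius reciprocity, $E^+/E_1$ has length one on the divisors $\brho_i\nu^{1/2}\simeq(\brho_j'')^\pm$ and is zero elsewhere. Indeed, on such a divisor a single piece $\brho_i\nu^{1/2}\rtimes B(\bpi)$ pairs with a single term of the Jacquet module of $\bsig$. In the same way, $E^+/E_2^+$ has length one on the divisors $\brho''_j\nu^{1/2}\simeq\brho_i^\pm$ and is zero elsewhere.

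The divisor $\brho_i\nu^{1/2}\simeq\brho_j''^\vee$ occurs in both lists and cancels. We obtain
\[
e^+=\sum_{i,j}\ord\gamma(\tfrac12,\brho_i\times\brho_j''^\vee),\qquad -e^-=\sum_{i,j}\ord\gamma(\tfrac12,\brho_i\times\brho_j'').
\]
This is the required dependence on the $\brho''_j$.

\emph{Step 3: the divisor of $C_0$.} The function $C_0^{-1}$ is a local coefficient of the kind studied in \cite{FG}. Factor $M$ into operators of rank one. By \eqref{eq:hered} and \cite{Sha}, those coming from general linear groups contribute the inverse Rankin--Selberg $\gamma$-factors, up to units. We are left with $\rho\nu^s\rtimes\pi_c$, for unitary $\rho$ and real $s$.

If $\rho$ is not self-dual, neither side of the formula has a zero or a pole. Otherwise let $\alpha$ be as in (T2). If $\alpha=0$, then $M(s)$ is regular and invertible. By (T2) and (T3) the parameter of $\sigma_c$ does not involve $\rho$, and again neither side has a zero or a pole.

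Let $\alpha>0$. Then $M(s)$ has a simple pole at $0$ with invertible residue. Elsewhere it is regular, and it is invertible except at $\pm\alpha$, where $M(-s)M(s)$ has a simple zero. So $C_0$ has a simple pole at $0$ and a simple zero at exactly one of $\pm\alpha$. The zero is at $\alpha$ if and only if the square-integrable kernel of $M(\alpha)$ pairs with $\sigma_c$.

By (T2) and (T3), the chain of $\sigma_c$ starts with $\rho S_{2\alpha-2}$ (it is empty if $\alpha\leq1$) or with $\rho S_{2\alpha}$. By \eqref{eq:flip}, the zero is at $\alpha$ in the first case and at $-\alpha$ in the second.

Now apply \eqref{eq:order} to the two chains. If $\rho$ is of type $H$, include the zero at $0$ and the pole at $1/2$ of $\gamma(2s,R\rho)$. In the quotient of $\gamma$-factors everything cancels, except for a pole at $0$ and a zero at $\alpha$ in the first case, or at $-\alpha$ in the second.
\end{proof}

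\section{Restriction of complementary series}\label{s:comp}

We keep the notation of \S\ref{ss:measure}, and we tacitly take $\fs^+$-parts of all representations of $H^+$. Let $\pi\in\Pi_\psi$. For $\sigma$ in $\fs$ put
\[
x_\sigma=\lambda(\sigma)-\lambda(\psi^-).
\]
In integrals over the spectrum of $\cH(\pi)$ we write $\sigma$ for $\varrho\nu^{iy}\rtimes\sigma$. We write $\mu_v$ for the spectral measure of a vector $v$. The infinitesimal characters of the unitary representations in $\fs$ lie in a compact set.

\subsection{The invariant form}

We consider two cases. In the \emph{simple case}, $\tau=\delta$ is square-integrable of type $H$. In the \emph{double case}, $\tau=\delta\times\delta^\vee$ with $\delta$ any square-integrable representation. Put $I_s=\tau\nu^s\rtimes\pi$.

\subsubsection{The open orbit}

Suppose first that $H^+$ has corank one in the group of $I_s$. Restrict functions to the open $H^+$-orbit and apply a Whittaker functional of $\tau$. For $\Re s=0$ this gives a map
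\[
T_s:I_s\longrightarrow\cH(\pi),\qquad T_s\circ j_s=\mathrm{id}.
\]
It is an isometry with dense image, because the inner product of $\tau$ is that of its Kirillov model \cite{Ber1}. This holds for every tempered $\tau$. In particular $\cH(\chi\rtimes\pi)\simeq\cH(\pi)$ for a unitary character $\chi$.

We may therefore always assume that the corank is one, by inducing $\pi$ with unitary characters. We take them in inertial classes that are not self-dual and are unrelated to all the data. This changes neither $\psi^-$ nor $\cH(\pi)$, and it commutes with $N(s)$.

The map $T_s$ extends to $\Re s\geq0$. To see this, choose the base point in the open orbit. Let $X$ be the isotropic space defining the parabolic subgroup, and let $v_0$ be the vector fixed by $H^+$. For $h\in H^+$, let $g(h)\in\GL(X)$ be the linear part of its Iwasawa decomposition. For a flat section $f$ we have
\[
T_sf(h)=|\det g(h)|^s\,T_0f(h).
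\]
The last row of $g(h)$ is the linear form $\langle g(h)\,\cdot\,,v_0\rangle$ on $X$. It is bounded because $h$ fixes $v_0$. By the support property of Whittaker functions, $|\det g(h)|$ is bounded on the support of $T_0f$. So $T_sf\in\cH(\pi)$ is holomorphic for $\Re s>0$ and continuous for $\Re s\geq0$.

\subsubsection{Positivity}

For $f\in I_s$ and $f'\in I_{\bar s}$ put $h_s(f,f')=\langle N(s)f,f'\rangle$. After scaling $N(s)$ by a constant, $h_s$ is positive semi-definite for $0\leq s\leq1/2$.

In the simple case, $I_0$ is irreducible by (A1). The operator $N(s)$ is invertible for $0\leq s<1/2$ because $\lambda(\psi)$ is half-integral. Positivity follows by continuity. By (A4), $h_{1/2}$ is the pull-back of the inner product of $\pi_\delta$.

In the double case, $h_s$ is the pull-back of the positive form on $(\delta\nu^s\times\delta\nu^{-s})\rtimes\pi$ under the operator induced from $N(s)$ on $\delta^\vee\nu^s\rtimes\pi$. Say that $\delta=\rho S_a$ is \emph{in general position} if $\rho$ is not self-dual and does not occur in $\psi$. That operator is then invertible, and $h_{1/2}$ is the pull-back of the inner product of $\Speh(\delta,2)\rtimes\pi$.

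When $\delta$ is replaced by $\delta_t=\delta\nu^{it}$ in the double case, we use Jacquet integrals as Whittaker functionals. Then $j_s$ and $h_s$ are continuous in $(s,t)\in[0,\frac12]\times\mathbb R$.

\subsubsection{The multiplier}

By Proposition \ref{prop:fe} we have $\ell_{-s}\circ N(s)=C(s,\sigma)\ell_s$. Up to a monomial,
\[
C(s,\sigma)=\gamma(s+\tfrac12,\tau\otimes x_\sigma)\,\frac{L(1+2s,R\tau)}{L(1-2s,R\tau)}\prod_i\frac{L(\frac{b_i+1}2+s,\tau\times\delta_i)}{L(\frac{b_i+1}2-s,\tau\times\delta_i)} .
\]
The last product is what remains of $\gamma(s+\frac12,\tau\times\psi^-)L(1+s,\tau\times\psi)/L(1-s,\tau\times\psi)$ after cancellation. Since $b_i\geq1$, we can write
\begin{equation}\label{eq:C}
C(s,\sigma)=u(s,\sigma)\,L(1-2s,R\tau)^{-1}\,\gamma(s+\tfrac12,\tau\otimes x_\sigma).
\end{equation}
For $0\leq\Re s\leq1/2$, the function $u$ is holomorphic in $s$, continuous in all the variables, and bounded above and below.

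The factor $L(1-2s,R\tau)^{-1}$ has no zero for $\Re s<1/2$. It has a simple zero at $1/2$ in the simple case, and also in the double case if $\delta$ is not of type $H$. In the double case, for real $s$, the absolute value of the $\gamma$-factor is $|\gamma(s+\frac12,\delta\otimes x_\sigma)|^2$.

Disintegrate $\cH(\pi)$ over a measure $\mu$. The $\sigma$-component of $T_s$ is $\ell_s$ whenever $P_s(\sigma)\neq0$. For each $\sigma$ this excludes only a discrete set of $s$. The $\gamma$-factor in \eqref{eq:C} has absolute value one on the imaginary axis. By Fubini's theorem and continuity we obtain, for all $s$ with $\Re s=0$,
\begin{equation}\label{eq:master}
h_s(f,f')=\int C(s,\sigma)\,\big\langle(T_sf)_\sigma,(T_{\bar s}f')_\sigma\big\rangle\,d\mu(\sigma).
\end{equation}

\subsection{Continuation to the strip}

\begin{prop}\label{prop:strip}
For $\mu_\pi$-almost all $\sigma$, the virtual representation $x_\sigma$ is half-integral. Formula \eqref{eq:master} holds for $0\leq s<1/2$, and there $C(s,\sigma)\geq0$ almost everywhere.
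\end{prop}

\begin{proof}
Let $v\in B_{n^+}(\pi)$ and let $z$ be in the Bernstein centre. On the imaginary axis, \eqref{eq:master} gives
\[
h_s\big(j_s(zP_{-s}v),j_{\bar s}v\big)=\int zP_{-s}\,C(s,\cdot)\,d\mu_v .
\]
The factor $P_{-s}$ clears the denominators of $C$ that depend on $\sigma$. So the identity continues to $0<s<1/2$.

For such $s$, let $\mu'$ be the spectral measure of $j_sv$ for the form $h_s$. By the Stone--Weierstrass theorem, $P_{-s}\mu'=P_{-s}C(s,\cdot)\mu_v$ as measures on the Bernstein variety. Hence $C(s,\cdot)\geq0$ almost everywhere on the set $P_{-s}\neq0$, and
\[
\int_{P_{-s}\neq0}C(s,\cdot)\,d\mu_v\leq h_s(j_sv,j_sv).
\]

Apply this in the double case to $\delta_t$, and integrate over a compact set of $(s,t)\in(0,\frac12)\times\mathbb R$. We find that for almost all $\sigma$ the function $|\gamma(w+\frac12,\delta\otimes x_\sigma)|^2$ is locally integrable in the strip $0<\Re w<1/2$. Therefore it has no pole there.

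Suppose that $x_\sigma$ is not half-integral. Let $\rho\nu^y$ occur in $x_\sigma$ with $y\notin\frac12\mathbb Z$ maximal. Then $y>0$, and the multiplicity is positive because $\lambda(\psi^-)$ is half-integral. Write $y=a/2-w$ with $a\geq1$ and $0<w<1/2$. By \eqref{eq:order}, the factor $\gamma(\cdot,\rho S_a\otimes x_\sigma)$ has a pole at $w+1/2$. So these $\sigma$ form a null set.

For half-integral $x_\sigma$, the $\gamma$-factor in \eqref{eq:C} is a monomial times a bounded number of factors
\[
\frac{1-\beta q^{-s}}{1-\bar\beta q^{s}},\qquad |\beta|\in q^{\frac12\mathbb Z}.
\]
Those with $|\beta|=1$ are monomials. So $C(s,\sigma)$ is uniformly bounded for $0\leq\Re s\leq\frac12-\epsilon$. For polynomial sections, both sides of \eqref{eq:master} are then holomorphic in the open strip and continuous up to $\Re s=0$. They agree on that line, hence in the strip. Finally $P_{-s}\neq0$ almost everywhere for $0<s<1/2$, which gives the positivity.
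\end{proof}

\subsection{Atoms}

\begin{prop}\label{prop:atoms}
Let $\sigma$ be an atom of $\mu_\pi$.
\begin{enumerate}
\item If $\delta$ is not of type $H$, then $m_\delta(x_\sigma)\leq0$.
\item If $\delta$ is of type $H$, then $m_\delta(x_\sigma)\leq1$. In case of equality, $\pi_\delta\neq0$ and $\sigma$ is an atom of $\mu_{\pi_\delta}$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $p$ be the spectral projection of $\cH(\pi)$ onto the circle $\{\varrho\nu^{iy}\rtimes\sigma\}$, and put $m=m_\delta(x_\sigma)$. By \eqref{eq:C} and Proposition \ref{prop:strip}, there is $c>0$ such that, for $s$ close to $1/2$,
\[
h_s(j_sv,j_sv)\geq c\,(\tfrac12-s)^{e}\,\|pv\|^2 .
\]
Here $e=1-m$ in the simple case, and $e=1-2m$ in the double case with $\delta$ not of type $H$. The left side is bounded as $s\to1/2$, so $e\geq0$.

If $m=1$ in the simple case, we get $c\|pv\|^2\leq h_{1/2}(j_{1/2}v,j_{1/2}v)$. Thus $p$ defines a non-zero bounded equivariant map from a subrepresentation of $\cH(\pi_\delta)$ to $p\cH(\pi)$.
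\end{proof}

\begin{prop}\label{prop:weak}
If $\delta$ is of type $H$, then $\cH(\pi_\delta)$ is weakly contained in $\cH(\pi)$.
\end{prop}

\begin{proof}
For $s<1/2$, Proposition \ref{prop:strip} shows that $C(s,\cdot)^{1/2}T_s$ embeds $(I_s,h_s)$ isometrically in $\cH(\pi)$. As $s\to1/2$, the matrix coefficients of $(I_s,h_s)$ tend to those of $\pi_\delta$, uniformly on compact sets.
\end{proof}

\subsection{The continuous spectrum}

Let $J$ be a compact interval of positive length such that $\delta_t$ is in general position for $t\in J$. Put
\[
\pi_t=\Speh(\delta_t,2)\rtimes\pi,\qquad X_J=\{\sigma\ :\ m_{\delta_t}(x_\sigma)\geq1\text{ for some }t\in J\}.
\]
Let $i_t:B_{n^+}(\pi)\to\cH(\pi_t)$ be the map induced by $j_{1/2}$ in the double case.

\begin{prop}\label{prop:cont}
There is a measurable function $\omega\geq0$, positive exactly on $X_J$ up to a null set, such that for all $v\in B_{n^+}(\pi)$
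\[
\int_J\|i_tv\|^2\,dt=\int\omega\,d\mu_v .
\]
\end{prop}

\begin{proof}
Let $C_t$ be the multiplier attached to $\delta_t$, and put $\omega_\epsilon(\sigma)=\int_JC_t(\frac12-\epsilon,\sigma)\,dt$. By Proposition \ref{prop:strip}, the left side is the limit of $\int\omega_\epsilon\,d\mu_v$ as $\epsilon\to0$.

Put $g_\sigma(w)=\gamma(w+\frac12,\delta\otimes x_\sigma)$. By \eqref{eq:C}, $C_t(\frac12-\epsilon,\sigma)$ is the product of $\epsilon\,|g_\sigma(\frac12-\epsilon+it)|^2$ with a continuous function that is bounded above and below. So $\omega_\epsilon(\sigma)$ has a limit $\omega(\sigma)$. It is infinite if $g_\sigma$ has a multiple pole on $\frac12+iJ$. Otherwise, by the Poisson kernel, it is comparable to the sum $Q_J(\sigma)$ of the squared absolute values of the residues on that segment. These poles are the $\frac12+it$ with $m_{\delta_t}(x_\sigma)\geq1$, so $\omega$ is positive exactly on $X_J$.

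It remains to pass to the limit under the integral. Let $J'$ be a slightly larger interval of the same kind. By Fatou's lemma applied to $J'$, the poles on $\frac12+iJ'$ are simple for almost all $\sigma$, and $Q_{J'}$ is $\mu_v$-integrable.

The number of poles of $g_\sigma$ near this segment is bounded, and their real parts are half-integers. So we can surround $\frac12+iJ$ by a thin rectangle lying over $J'$ whose boundary stays at a fixed distance from the poles and from $\frac12+iJ$. On this boundary $g_\sigma$ is bounded independently of $\sigma$. By Cauchy's formula, near $\frac12+iJ$ the function $g_\sigma$ is the sum of its polar parts in the rectangle and of a uniformly bounded function. Hence $\omega_\epsilon\ll1+Q_{J'}$, and dominated convergence applies.
\end{proof}

\section{Proof of the unitary branching law}\label{s:proof}

We first describe the fibres. The representation to which the Bessel functor is applied in \eqref{eq:des} is zero or lies in the packet of $\psi\oplus\bigoplus\delta'_i\boxtimes S_2$. By Theorem \ref{thm:top}, its Bessel module is a sum of at most $|K|$ distinct members of the packet of $\psi^-\oplus\bigoplus\delta'_i$. For almost all $\phi$, the summands of $\tau$ are in general position. By (A1), induction by $\tau$ then keeps these members irreducible and distinct. This proves the assertions of Theorem \ref{thm:main} on $\Des(\pi,\phi)$. Every constituent $\sigma$ of $\Des(\pi,\phi)$ satisfies
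\begin{equation}\label{eq:xphi}
x_\sigma=\lambda(\phi),
\end{equation}
so it determines $\phi$.

Definition \eqref{eq:des} makes sense for every $n$ and for $\pi$ on any $\rO(V_m)$. Fix $n$ and $\fs$.

\begin{prop}\label{prop:ind}
Let $\pi\in\Pi_\psi$ and $d=n-\dim\psi^-$. A Borel subset of the unitary dual of $\fs$ is $\mu_\pi$-null if and only if, for almost all $\phi\in\Phi_d$, it contains no constituent of $\Des(\pi,\phi)$.
\end{prop}

\begin{proof}
We use induction on $d$. Only finitely many inertial classes of $\delta$ are needed, since the exponents of the unitary representations in $\fs$ are bounded. The groups that occur therefore have bounded rank, and one choice of $\varrho$ serves throughout.

If $d\leq0$, the assertion follows from Theorem \ref{thm:top} and Lemma \ref{lem:measure}(1). Let $d>0$.

\emph{The continuous part.} Let $\delta=\rho S_a$ and $J$ be as in Proposition \ref{prop:cont}. The induction hypothesis applies to $\pi_t$, with $d-2\dim\delta$ in place of $d$. Since $\delta_t$ is in general position, the operations $\pi\mapsto\pi_{\delta'}$ commute with induction by $\Speh(\delta_t,2)$. By Corollary \ref{cor:top}(1),
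\begin{equation}\label{eq:dest}
\Des(\pi_t,\phi')=\Des(\pi,\phi'\oplus\delta_t\oplus\delta_t^\vee).
\end{equation}

We claim that $i_t$ has dense image. Almost every $\sigma$ in the orthogonal complement of the image receives a non-zero map from the cokernel of $j_{1/2}$. Each non-zero derivative of $\delta$ other than the last contains $\rho\nu^{(a-1)/2}$ in its cuspidal support. So by Lemma \ref{lem:mackey}(1), $\lambda(\sigma)$ contains $\rho\nu^{it+(a+1)/2}$. By induction and \eqref{eq:xphi}, this happens only on a $\mu_{\pi_t}$-null set. This proves the claim.

By Proposition \ref{prop:cont}, the maps $v\mapsto(i_tv)_{t\in J}$ and $v\mapsto\omega^{1/2}v$ define isomorphic completions of $B_{n^+}(\pi)$. By the claim, the spectral measure class of the first is $\int_J\mu_{\pi_t}\,dt$. That of the second is the restriction of $\mu_\pi$ to $X_J$. So these two classes are equal.

Let $\delta$ and $J$ run through a countable family that covers all $\delta_t$ in general position, and let $X$ be the union of the $X_J$. The maps $(t,\phi')\mapsto\phi'\oplus\delta_t\oplus\delta_t^\vee$ cover the non-discrete part of $\Phi_d$ up to a null set, and they respect Lebesgue classes. By \eqref{eq:dest}, the restriction of $\mu_\pi$ to $X$ is exactly the contribution of the non-discrete $\phi$.

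\emph{The complement of $X$ is atomic.} Suppose that $x_\sigma$ is half-integral and involves some $\rho$ in general position. The multiplicities of the $\rho\nu^y$ in $x_\sigma$ are non-negative. If $(a-1)/2$ is the largest such exponent, then $m_{\rho S_a}(x_\sigma)\geq1$, so $\sigma\in X$. By Proposition \ref{prop:strip}, outside $X$ the measure $\mu_\pi$ is therefore carried by countably many infinitesimal characters. Hence it is atomic there.

\emph{Every atom is a descent.} Let $\sigma$ be an atom. By \eqref{eq:sum} we have $\sum_\delta m_\delta(x_\sigma)\dim\delta=d>0$, so $m_\delta(x_\sigma)\geq1$ for some $\delta$. By Proposition \ref{prop:atoms}, $\delta$ is of type $H$, we have $m_\delta(x_\sigma)=1$, and $\sigma$ is an atom of $\mu_{\pi_\delta}$.

By induction and \eqref{eq:xphi}, $\sigma\subset\Des(\pi_\delta,\phi')$ for some discrete $\phi'$. Put $\phi=\phi'\oplus\delta$. Then $x_\sigma=\lambda(\phi)$, and $\phi$ is discrete because $m_\delta(x_\sigma)=1$. We may repeat the argument with $\delta$ the first summand of $\phi$ in the chosen order. This gives $\sigma\subset\Des(\pi,\phi)$.

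\emph{Every discrete descent is an atom.} Let $\phi$ be discrete with first summand $\delta$, and let $\sigma\subset\Des(\pi,\phi)$ lie in $\fs$. By induction, $\sigma$ is an atom of $\mu_{\pi_\delta}$. By Proposition \ref{prop:weak}, some $\varrho\nu^{iy}\rtimes\sigma$ lies in the support of $\cH(\pi)$.

We have shown that $x_{\sigma'}\in\lambda(\Phi_d)$ for $\mu_\pi$-almost all $\sigma'$. The components of $\Phi_d$ are compact, finitely many of them are involved, and $\lambda$ is injective on $\Phi_d$. So $\lambda(\phi)$ is an isolated point. Hence $\varrho\nu^{iy}\rtimes\sigma$ lies in the support of the summand of $\cH(\pi)$ on which $x_{\sigma'}=\lambda(\phi)$.

This summand is carried by the circles $\{\varrho\nu^{iy}\rtimes\sigma'\}$ over finitely many atoms $\sigma'$. These circles are closed in the unitary dual, since they are compact continuous families of irreducible induced representations. So $\sigma$ is one of the $\sigma'$.
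\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $W_n=W$. By Lemma \ref{lem:measure}(2) and Proposition \ref{prop:ind}, the two sides of the asserted isomorphism have the same spectral measure class on every Bernstein component.

The right side is multiplicity free, by \eqref{eq:xphi} and the description of the fibres. On the left side, the multiplicity of almost every $\sigma$ is at most $\dim\Hom_H(\pi,\sigma)$, computed on smooth vectors \cite{Ber2}. This is at most one \cite{AGRS}. Two multiplicity free unitary representations with the same spectral measure class are isomorphic.
\end{proof}

\end{document}
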